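\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cH}{\mathcal H}
\newcommand{\cG}{\mathcal G}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cN}{\mathcal N}
\newcommand{\ep}{\varepsilon}
\newcommand{\be}{\mathbf e}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\gap}{\operatorname{gap}}
\newcommand{\erf}{\operatorname{erf}}
\newcommand{\Law}{\operatorname{Law}}
\newcommand{\TV}{d_{\rm TV}}

\title[Spectral gap and cutoff for the conservative excursion]
{Spectral gap and cutoff for the conservative evolution of the Brownian excursion}
\author{Claude}
\date{Autonomous unpublished manuscript}

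\begin{document}

\begin{abstract}
We study the relaxation of the fourth order stochastic partial differential equation with reflection whose invariant measure is the law of the Brownian excursion with area $c$. As $c\to0$, the spectral gap is asymptotic to $\lambda c^{-4}$, where $\lambda=4\pi^2\omega^3/9$ and $-\omega$ is the first zero of the Airy function. The process has a cutoff in total variation at time $\lambda^{-1}c^4\log(1/c)$, and we identify the limit profile for all initial conditions. The proof uses neither a comparison principle for the process nor uniform convexity. It shows that, for log-concave measures, such results follow from one estimate on the invariant measure. It also applies to the one-dimensional Ginzburg--Landau model with an arbitrary convex potential.
\\ \\
2020 \textit{Mathematics Subject Classification: 60H15, 60J65, 60K35, 37A25, 49Q22}
\\ \\
\textit{Keywords: Brownian excursion; stochastic partial differential equations with reflection; spectral gap; cutoff; entropic repulsion; log-concave measures}
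\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to determine when and how the conservative evolution of the Brownian excursion reaches equilibrium. This evolution was constructed by Zambotti \cite{za}. It is a Markov process, reversible for the law $\nu_c$ of the normalized Brownian excursion conditioned to have area $c>0$, and it is a weak solution of
\begin{equation}\label{spde}
\partial_t u=-\partial_\theta^2\left(\partial_\theta^2u+\eta\right)+\sqrt2\,\partial_\theta\dot W,
\qquad u\geq0,\quad \eta\geq0,\quad \int u\,d\eta=0 .
\end{equation}
Here $\theta\in[0,1]$, $\dot W$ is a space-time white noise, and $u$ vanishes at the endpoints, through which there is no flux. Equations of this type describe an interface above a hard wall with conserved volume \cite{deza,zaf}. A periodic version of $\nu_c$ is the Gibbs measure of a thin film with thermal noise \cite{ggko}.

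We consider the limit $c\to0$. By scaling, this is the thermodynamic limit of an interface of length $N=c^{-2}$ and mean height one. The wall is then felt everywhere, and the linear part of \eqref{spde} no longer sets the speed of relaxation. We shall see that, on the time scale $c^4$, the profile $u/c$ follows the second order equation
\begin{equation}\label{ultra}
\partial_ty=-\frac{4\omega^3}{27}\,\partial_\theta^2\left(y^{-3}\right),
\end{equation}
where $-\omega=-2.338\ldots$ is the first zero of the Airy function. Our main result is that \eqref{ultra} still governs the process on the much longer times needed for mixing. Its linearization gives the asymptotic spectral gap and the leading order of the mixing time. Its nonlinear part fixes the second order term of the mixing time, and the distance to equilibrium converges to an error function: see Theorem \ref{main} below.

Sharp results of this kind are known for some conservative systems whose averages solve a closed linear equation. Lacoin \cite{la} found the cutoff profile of the exclusion process on the circle. Caputo, Labb\'e and Lacoin \cite{cll} found the gap and the cutoff time of the heat-bath dynamics of convex interfaces. In both cases linear eigenfunctions and monotone couplings are available, and \eqref{spde} offers neither. For the Ginzburg--Landau diffusion the hydrodynamic equation is nonlinear \cite{gpv}, as it is for its continuum version \cite{fu}. There the published estimates that we know of give the order of the gap and of the logarithmic Sobolev constant, under various conditions on the potential \cite{ca,bw,bm,mo}. Salez \cite{sa} proved that a diffusion with non-negative curvature has a cutoff as soon as the product of the gap and the mixing time diverges; his theorem does not locate the cutoff or describe its profile. Barrera and Jara \cite{bj} obtained Gaussian profiles for small random perturbations of a fixed, smooth and strongly stable vector field in $\R^d$. The picture we find is similar to theirs, but here the macroscopic drift is absent from the equation and is produced by the noise and the wall.

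We deduce the result from a general criterion, Theorem \ref{gen}, whose hypotheses concern only the invariant measure. The criterion also yields the asymptotic gap and the cutoff profile of the one-dimensional Ginzburg--Landau diffusion, for every convex potential on the line or on the half-line: see Theorem \ref{gl}.

\section{The main results}\label{results}

We now fix the notation and state the two main theorems.

\subsection{The Hilbert space and the dynamics}

For a finite signed measure $z$ on $[0,1]$ we write $\la g,z\ra:=\int g\,dz$. An integrable function is identified with the measure having that density. If $z$ has total mass $0$, we set
\[
U_z(\theta):=z([0,\theta]),\qquad \|z\|:=\|U_z\|_{L^2(0,1)} .
\]
The completion for this norm is a Hilbert space $H$, with scalar product $(\cdot,\cdot)$; it is the space $H_0$ of \cite{za}. For a function $g$ defined everywhere on $[0,1]$, $\|g\|_2$ and $\|g\|_\infty$ are the usual norms, and $\|g\|_{BV}$ is $\|g\|_\infty$ plus the total variation of $g$.

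Let $\gamma$ be a log-concave probability measure on a translate of $H$, with support $K$. By \cite[Theorem 1.2]{asz}, the form $\int\|\nabla\varphi\|^2d\gamma$, with the gradient taken along the affine hull of $K$, is closable. Its closure is associated with a Markov process which can be started at every point of $K$. We call this process the \emph{diffusion of} $\gamma$.

The solution $u$ of \eqref{spde} given by \cite[Theorem 2.3]{za} is the diffusion of $\nu_c$. Its state space is the set $K_c$ of non-negative measures of mass $c$ on $[0,1]$. We denote its spectral gap by $\gap(c)$.

\subsection{The limit equation}\label{limeq}

Let $I$ be either $(0,\infty)$ or $\R$, and let $f\in C^\infty(I)$ satisfy $f''>0$. We set
\[
D:=f''(1),\qquad \lambda:=\pi^2D .
\]
A \emph{smooth profile} is the restriction to $[0,1]$ of a smooth, even, $2$-periodic function $y$ with values in $I$ and $\int_0^1y=1$. Let $\cK$ be the closure of the set of smooth profiles in $1+H$. If $I=\R$ then $\cK=1+H$. If $I=(0,\infty)$ then $\cK$ is the compact set of probability measures on $[0,1]$, with the weak topology.

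If $y_0$ is a smooth profile, the problem
\begin{equation}\label{pde}
\partial_ty=\partial_\theta^2f'(y),\qquad \partial_\theta y(t,0)=\partial_\theta y(t,1)=0,
\end{equation}
has a global smooth solution $y_t=S_ty_0$, which is a smooth profile with values in $[\min y_0,\max y_0]$; see \cite{lsu}. Two solutions satisfy
\[
\frac d{dt}\|y-\bar y\|^2=-2\la f'(y)-f'(\bar y),y-\bar y\ra\le0 .
\]
Hence $(S_t)$ extends uniquely to a contraction semigroup on $\cK$. Moreover
\begin{equation}\label{L2}
\|y_t-1\|_2\le \exp\Big(-\pi^2t\min_{[\min y_0,\max y_0]}f''\Big)\,\|y_0-1\|_2 ,
\end{equation}
so that, by density, $S_tx\to1$ as $t\to\infty$ for every $x\in\cK$. The \emph{amplitude} of $x\in\cK$ is the number $a(x)$ such that
\begin{equation}\label{amp}
\lim_{t\to\infty}e^{\lambda t}\,(S_tx-1)=2a(x)\cos(\pi\,\cdot)\qquad\text{in }H .
\end{equation}
The existence of this limit is part of the statements below.

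\subsection{Relaxation of the excursion with small area}

We write $\TV$ for the total variation distance, with values in $[0,1]$, and $\erf(r):=2\pi^{-1/2}\int_0^re^{-v^2}dv$.

\begin{theorem}\label{main}
Let $I=(0,\infty)$ and $f(y)=2\omega^3/(27y^2)$, so that \eqref{pde} is \eqref{ultra} and
\[
D=\frac{4\omega^3}9,\qquad \lambda=\frac{4\pi^2\omega^3}9\approx56.07 .
\]
Let $x_c,x$ be probability measures on $[0,1]$ with $x_c\to x$ weakly as $c\to0$, and let $u_0=c\,x_c$. For $s\in\R$ set $t(c,s):=c^4\left(\lambda^{-1}\log(1/c)+s\right)$. Then, as $c\to0$:
\begin{itemize}
\item[(a)] $c^4\gap(c)\to\lambda$.
\item[(b)] $\E\|c^{-1}u_{c^4t}-S_tx\|^2\to0$ for all $t\ge0$. The limit \eqref{amp} exists and $a$ is continuous.
\item[(c)] For all $s\in\R$,
\[
\TV\big(\Law(u_{t(c,s)}),\nu_c\big)\to\erf\Big(\tfrac13\,\omega^{3/2}\,|a(x)|\,e^{-\lambda s}\Big).
\]
\item[(d)] We have $\max|a|=a(\delta_0)>0$, and for all $s\in\R$,
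\[
\sup_{u_0\in K_c}\TV\big(\Law(u_{t(c,s)}),\nu_c\big)\to\erf\Big(\tfrac13\,\omega^{3/2}\,a(\delta_0)\,e^{-\lambda s}\Big).
\]
\end{itemize}
\end{theorem}

\noindent Thus, in the limit, the slowest initial condition has all its mass at one endpoint. By (d), the worst-case distance reaches a level $\delta\in(0,1)$ at time
\[
\frac{c^4}\lambda\left(\log\frac1c+\log\frac{\omega^{3/2}\,a(\delta_0)}{3\erf^{-1}(\delta)}+o(1)\right).
\]

\subsection{A criterion on the invariant measure}

Let $I$ and $f$ be as in subsection \ref{limeq}, and let $N$ range over an unbounded set of positive numbers. Let $\gamma_N$ be a log-concave probability measure on $1+H$, carried by finite signed measures, with support $K_N\subset\cK$.

For a compact interval $J\subset I$ and $M<\infty$, let $\cY(J,M)$ be the set of $M$-Lipschitz functions $y:[0,1]\to J$ with $\int_0^1y=1$. For such $y$ we define
\[
\gamma_N^y(dx):=\frac1{Z}\,e^{N\la f'(y),x\ra}\,\gamma_N(dx),\qquad
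\sigma_y^2(g):=\min_{b\in\R}\int_0^1\frac{(g-b)^2}{f''(y)}\,d\theta ,
\]
where $Z$ is the normalization constant. Notice that $\gamma^1_N=\gamma_N$.

\begin{definition}\label{defL}
The family $(\gamma_N)$ has \emph{free energy} $f$ if, for all $J$ and $M$, the measures $\gamma_N^y$ are well defined and
\begin{equation}\label{L}
\log\int e^{N\la g,x-y\ra}\,\gamma_N^y(dx)=\frac N2\,\sigma_y^2(g)+O\big(N\|g\|_\infty\|g\|_2^2\big)+o(1)
\end{equation}
as $N\to\infty$ and $\|g\|_{BV}\to0$, uniformly in $y\in\cY(J,M)$.
\end{definition}

No relation between $N$ and $\|g\|_{BV}$ is imposed in \eqref{L}. We denote by $X_t$ the diffusion of $\gamma_N$ at time $t/N$, and by $\gap_N$ the spectral gap of $X$.

\begin{theorem}\label{gen}
Suppose that $(\gamma_N)$ has free energy $f$. Let $X_0=x_N\in K_N$ with $x_N\to x\in\cK$, and set $t_N:=(2\lambda)^{-1}\log N$. Then, as $N\to\infty$:
\begin{itemize}
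\item[(a)] $\gap_N\to\lambda$.
\item[(b)] $\E\|X_t-S_tx\|^2\to0$ for all $t\geq0$. The limit \eqref{amp} exists, and $a$ is continuous on $\cK$ and not identically $0$.
\item[(c)] For all $s\in\R$,
\[
\TV\big(\Law(X_{t_N+s}),\gamma_N\big)\to\erf\Big(\tfrac12\sqrt D\,|a(x)|\,e^{-\lambda s}\Big).
\]
\item[(d)] If $I=(0,\infty)$, then $\max|a|=a(\delta_0)$, and the supremum over $X_0\in K_N$ of the distance in {\rm(c)} converges to $\erf(\frac12\sqrt D\,a(\delta_0)e^{-\lambda s})$.
\end{itemize}
\end{theorem}

\subsection{Remarks on the proof}

A hydrodynamic limit holds on bounded time intervals and up to an error $o(1)$. For a cutoff profile one has to follow the process for a time of order $\log N$, down to the scale $N^{-1/2}$, with a relative error which vanishes in the limit. Log-concavity makes the dynamics non-expansive, but it does not provide the rate $\lambda$.

We use the variational inequality of Ambrosio, Savar\'e and Zambotti \cite{asz}, tested against the measures $\gamma_N^y$. The use of these local equilibria goes back to Yau \cite{yau}, and gradient flows have been applied to hydrodynamics in \cite{fa}. The point here is an exact cancellation, which makes the inequality reproduce the explicit Euler scheme for \eqref{pde}; see Lemma \ref{euler}. It follows that, at distance $r$ from the flat profile, the process obeys the linearized equation up to a relative error $r^\alpha+(r\sqrt N)^{-\alpha}$. These errors are summable over the scales between $N^{-1/2}$ and $1$.

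The proof works with the Dirichlet form and says nothing on the uniqueness of weak solutions of \eqref{spde}. We do not have a closed formula for $a(\delta_0)$.

\section{Tilting the excursion}\label{tilt}

In this section we reduce Theorem \ref{main} to Theorem \ref{gen}.

\subsection{An adiabatic estimate}

For $v>0$ let $\mathsf L_v:=-\frac12\partial_r^2+vr$ on $L^2(0,\infty)$, with Dirichlet condition at $0$. This is the operator behind the Ferrari--Spohn diffusion \cite{fs} and the Airy distribution \cite{ja}. Its spectrum is discrete. The lowest eigenvalue is simple and equals
\[
\mathsf E(v):=2^{-1/3}\,\omega\,v^{2/3},
\]
with a positive normalized eigenfunction $\psi_v$ proportional to ${\rm Ai}((2v)^{1/3}r-\omega)$. We set $\Lambda(h):=-\mathsf E(-h)$ for $h<0$. Then
\[
\sup_{h<0}\,(hy-\Lambda(h))=\frac{2\omega^3}{27y^2}=f(y),
\]
so that $\Lambda'(f'(y))=y$ and $\Lambda''(f'(y))=1/f''(y)$.

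Let $\beta$ be a Brownian motion. For $v:[0,L]\to(0,\infty)$ we define
\[
\mathsf T\varphi(r):=\E_r\left[\exp\Big(-\int_0^L\big(v(s)\beta_s-\mathsf E(v(s))\big)\,ds\Big)\,\varphi(\beta_L)\,;\ \min_{[0,L]}\beta>0\right].
\]

\begin{lemma}\label{adia}
Let $J'\subset(0,\infty)$ be a compact interval and $V_0<\infty$. There are $C,\kappa>0$ with the following property. If $v:[0,L]\to J'$ has total variation at most $V_0$, and variation at most $\delta$ on each interval of length at most one, then in operator norm on $L^2(0,\infty)$
\[
\big\|\mathsf T-\psi_{v(0)}\la\psi_{v(L)},\cdot\,\ra_{L^2}\big\|\le C\left(\delta+e^{-\kappa L}\right).
\]
\end{lemma}

\noindent This lemma is proved in section \ref{adiaproof}. Let $\mu_N$ be the law of $\sqrt N\,e$, where $e$ is the normalized Brownian excursion, and set
\begin{equation}\label{ZN}
Z_N(h):=\int e^{N\la h,x\ra}\,\mu_N(dx).
\end{equation}

\begin{lemma}\label{grand}
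Let $h=f'(y)$. As $N\to\infty$ and $\|g\|_{BV}\to0$, uniformly in $y\in\cY(J,M)$,
\begin{equation}\label{GC}
\log\frac{Z_N(h+g)}{Z_N(h)}=N\int_0^1\big(\Lambda(h+g)-\Lambda(h)\big)\,d\theta+o(1).
\end{equation}
\end{lemma}

\begin{proof}
Set $v(s):=-(h+g)(s/N)$ and $R_s:=\sqrt N\,e_{s/N}$. Then $R$ is an excursion of duration $N$ and $Z_N(h+g)=\E\exp(-\int_0^Nv(s)R_s\,ds)$.

The pair $(R_1,R_{N-1})$ has density $c_N\,q(r)\,p^0_{N-2}(r,r')\,q(r')$, where $q(r)=re^{-r^2/2}$ and $p^0$ is the kernel of Brownian motion killed at $0$. Given this pair, the three pieces of the path are independent Bessel bridges of dimension $3$. Therefore
\[
Z_N(h+g)=c_N\exp\Big(N\int_{1/N}^{1-1/N}\Lambda(h+g)\,d\theta\Big)\,\la k_-,\mathsf Tk_+\ra_{L^2}.
\]
Here $\mathsf T$ corresponds to $v$ on $[1,N-1]$, and
\[
k_-(r):=q(r)\,\E\Big[\exp\Big(-\int_0^1v(s)R_s\,ds\Big)\,\Big|\,R_1=r\Big],
\]
while $k_+$ is defined in the same way at the other end.

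We have $\E[R_s\,|\,R_1=r]\le r+1$ for $s\le1$. Hence $q(r)e^{-C(r+1)}\le k_\pm(r)\le q(r)$, and $k_\pm$ changes by $O(\|g\|_\infty)$ in $L^2$ if $g$ is replaced by $0$. Lemma \ref{adia} applies with $\delta=C/N+\|g\|_{BV}$ and gives
\[
\la k_-,\mathsf Tk_+\ra_{L^2}=\la k_-,\psi_{v(1)}\ra_{L^2}\,\la k_+,\psi_{v(N-1)}\ra_{L^2}+o(1).
\]
The product is bounded away from $0$, and it changes by $o(1)$ if $g$ is replaced by $0$. The two boundary layers contribute $O(\|g\|_\infty)$ to the integral in \eqref{GC}.
\end{proof}

\subsection{Conditioning on the area}

The next lemma will be used again in section \ref{secgl}, so we state it for general $f$, with Legendre transform $\Lambda$.

\begin{lemma}\label{cond}
Let $\mu_N$ be log-concave probability measures, on $C([0,1])$ or on a finite-dimensional space of signed measures, such that \eqref{ZN} satisfies \eqref{GC}. Let $p_N$ be the density of $\la1,x\ra$ and $\mu_{N,m}$ the conditional law given $\la1,x\ra=m$. Suppose that $p_N(1)>0$ and that, for $h$ and $g$ as in \eqref{GC},
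\begin{equation}\label{cont}
m\mapsto p_N(m)\int e^{N\la h+g,x\ra}\,\mu_{N,m}(dx)
\end{equation}
is continuous near $m=1$. Then $\gamma_N:=\mu_{N,1}$ satisfies \eqref{L}.
\end{lemma}

\begin{proof}
Adding a constant to $g$ changes neither the left-hand side of \eqref{L} nor $\sigma^2_y(g)$. Since $\Lambda''$ is positive and continuous, we may add a constant of size $O(\|g\|_2)$ and assume that
\begin{equation}\label{centre}
\int_0^1\Lambda'(h+g)\,d\theta=1=\int_0^1\Lambda'(h)\,d\theta .
\end{equation}
Let $\pi_g$ be the density of $\zeta:=\sqrt N(\la1,x\ra-1)$ under the probability measure proportional to $e^{N\la h+g,x\ra}\mu_N(dx)$. It is log-concave, and \eqref{cont} gives its continuous version near $0$. Thus
\[
\int e^{N\la g,x\ra}\,\gamma_N^y(dx)=\frac{Z_N(h+g)}{Z_N(h)}\cdot\frac{\pi_g(0)}{\pi_0(0)} .
\]

We claim that $\pi_g(0)/\pi_0(0)\to1$. We may argue along a sequence of $(N,y,g)$ for which $\int_0^1\Lambda''(h)\,d\theta\to\sigma^2>0$. We apply \eqref{GC} to $g$ and to $g+s/\sqrt N$, and use \eqref{centre}. This shows that $\int e^{s\zeta}\pi_g(\zeta)\,d\zeta\to e^{s^2\sigma^2/2}$ for all $s\in\R$, so that $\zeta$ converges in law to $\cN(0,\sigma^2)$. For log-concave densities this implies pointwise convergence \cite[Proposition 2]{cs}. Hence $\pi_g(0)$ and $\pi_0(0)$ both tend to $(2\pi\sigma^2)^{-1/2}$, and the claim follows.

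By \eqref{GC} and Taylor's formula, the left-hand side of \eqref{L} is therefore
\[
\frac N2\int_0^1\Lambda''(h)\,g^2\,d\theta+O\big(N\|g\|_\infty\|g\|_2^2\big)+o(1).
\]
Finally \eqref{centre} gives $\int\Lambda''(h)g=O(\|g\|_2^2)$, whence $\int\Lambda''(h)g^2=\sigma_y^2(g)+O(\|g\|_2^4)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, given Theorem \ref{gen}]
Let $N=c^{-2}$, and let $\gamma_N$ be the image of $\nu_c$ under $u\mapsto u/c$, that is, $\mu_N$ conditioned on $\la1,x\ra=1$. These measures are log-concave \cite[section 7]{za}, and so is $\mu_N$, as a weak limit of Gaussian measures conditioned on convex sets.

We check \eqref{cont}. Let $p$ be the density of the area of $e$. By \cite[Theorem 2.1]{za}, $p$ is continuous and positive on $(0,\infty)$, and
\[
p(c)\,\nu_c(\Phi)=C\,\E\big[\Phi(V^c)\,\rho^c(V^c)\,1_{\{V^c\ge0\}}\big].
\]
Here the random path $V^c$ is continuous and non-decreasing in $c$, and the weight $\rho^c(V^c)$ is positive, bounded and continuous in $c$. The indicator is monotone in $c$. It cannot jump at a given $c$ with positive probability, since $p$ would then jump. By dominated convergence, $p(c)\nu_c(\Phi)$ is continuous in $c$ whenever $\Phi$ is bounded and continuous on non-negative paths. This gives \eqref{cont}, because $h+g<0$.

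By Lemmas \ref{grand} and \ref{cond}, $(\gamma_N)$ has free energy $f$. Comparing Dirichlet forms, $X_t$ has the law of $c^{-1}u_{c^4t}$. Finally $t_N=\lambda^{-1}\log(1/c)$ and $\frac12\sqrt D=\frac13\omega^{3/2}$.
\end{proof}

\section{The stationary measures}

In sections 4 to 8 we assume that $(\gamma_N)$ has free energy $f$, and we set $\ep:=1/N$. All estimates are meant for $N$ large. Neither the threshold on $N$ nor the constants $C$ depend on the initial condition, unless we say so. We write $W_2$ for the Wasserstein distance associated with $\|\cdot\|$, and $\cH(\cdot|\cdot)$ for the relative entropy.

The functions $\be_k:=\sqrt2\,k\pi\cos(k\pi\,\cdot)$, $k\geq1$, form an orthonormal basis of $H$, since $U_{\be_k}=\sqrt2\sin(k\pi\,\cdot)$. We define $B$ by $B\be_k=\lambda k^2\be_k$. Thus $B=-D\partial^2_\theta$ with Neumann conditions, and $e^{-tB}$ is the linearization of $S_t$ at $1$. We set $\cG:=\cN(0,B^{-1})$, and we denote by $\tilde\gamma_N$ the law of $\sqrt N(x-1)$ under $\gamma_N$.

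\begin{lemma}\label{stat}
We have $W_2(\gamma_N^y,\delta_y)\le C_{J,M}\sqrt\ep$ for all $y\in\cY(J,M)$. Moreover $\tilde\gamma_N\to\cG$ weakly in $H$, with convergence of the first two moments of each $(\be_k,\cdot)$.
\end{lemma}

\begin{proof}
We apply \eqref{L} to $g=\pm N^{-1/2}1_{[0,\theta]}$. This gives
\[
\int\cosh\big(\sqrt N\,U_{x-y}(\theta)\big)\,\gamma_N^y(dx)\le C_{J,M}
\]
uniformly in $\theta$. The first assertion follows by integrating over $\theta$.

Let now $y=1$, and apply \eqref{L} to $N^{-1/2}g$ with $g$ fixed. The Laplace transform of $\la g,z\ra$ under $\tilde\gamma_N$ converges to that of $\cN(0,\sigma_1^2(g))$. Since $(\be_k,z)=\frac{\sqrt2}{k\pi}\la\cos(k\pi\,\cdot),z\ra$, the coordinates converge jointly, with their moments, to those of $\cG$. By dominated convergence,
\[
\int\|z\|^2\,d\tilde\gamma_N\to\int_0^1\frac{\theta(1-\theta)}D\,d\theta=\sum_{k\ge1}\frac1{\lambda k^2}.
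\]
Hence $\sum_{k>n}\int(\be_k,z)^2d\tilde\gamma_N$ tends to $0$ as $N\to\infty$ and then $n\to\infty$, which gives the convergence in $H$.
\end{proof}

In particular, every $x\in\cK$ is a limit of points $x_N\in K_N$. The next lemma shows that the entropy controls the high frequencies.

\begin{lemma}\label{smooth}
Let $\mu$ be a probability measure and $w^2:=\ep(\cH(\mu|\gamma_N)+1)$. For all $\eta\in(0,1]$,
\begin{gather*}
\int\|(1-e^{-\eta B})(x-1)\|\,\mu(dx)\le C\big(w\eta^{1/4}+w^2\big),\\
\int\|x-1\|\,\mu(dx)\le C\big(w+w^2\big).
\end{gather*}
\end{lemma}

\begin{proof}
Let $G_\eta$ be the Neumann heat semigroup with diffusivity $D$, and set $g_\theta:=1_{[0,\theta]}-G_\eta1_{[0,\theta]}$. The function $G_\eta1_{[0,\theta]}$ is monotone with values in $[0,1]$, so $\|g_\theta\|_{BV}\le3$. Moreover
\[
\|g_\theta\|_2^2\le C\sum_{k\geq1}k^{-2}\big(1-e^{-\lambda k^2\eta}\big)^2\le C\sqrt\eta,
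\]
and $F(x):=\|(1-e^{-\eta B})(x-1)\|$ satisfies $F(x)^2=\int_0^1\la g_\theta,x-1\ra^2d\theta$.

The function $r\mapsto\cosh\sqrt r$ is convex. By Jensen's inequality and \eqref{L}, there is $s_0>0$ such that, for $0<s\le s_0$,
\[
\int e^{NsF}d\gamma_N\le2\int_0^1\!\!\int\cosh\big(Ns\la g_\theta,x-1\ra\big)\,\gamma_N(dx)\,d\theta\le Ce^{CNs^2\sqrt\eta}.
\]
The entropy inequality then gives $s\int F\,d\mu\le C(w^2+s^2\sqrt\eta)$, and we choose $s=\min(s_0,w\eta^{-1/4})$. For the second bound we repeat the argument with $g_\theta=1_{[0,\theta]}$ and with $1$ in place of $\eta$.
\end{proof}

\section{A general comparison result}

We first recall some facts on log-concave measures.

\begin{prop}\label{known}
Let $\gamma$ be log-concave with support $K$. Let $\nu_t^x$ and $P_t$ be the transition probabilities and the semigroup of its diffusion, and let $x,x'\in K$.
\begin{itemize}
\item[(a)] If $0\le s<t$ and $\sigma$ has finite second moment and finite entropy, then
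\[
W_2^2(\nu_t^x,\sigma)-W_2^2(\nu_s^x,\sigma)\le2(t-s)\big(\cH(\sigma|\gamma)-\cH(\nu_t^x|\gamma)\big).
\]
\item[(b)] $W_2(\nu^x_t,\nu^{x'}_t)\le\|x-x'\|$.
\item[(c)] If $\varphi$ is Lipschitz, then $\log P_te^\varphi\le P_t\varphi+t[\varphi]^2_{\rm Lip}$. In particular the variance of $\varphi$ under $\nu_t^x$ is at most $2t[\varphi]^2_{\rm Lip}$.
\item[(d)] If $\varphi$ is bounded and Borel, then $[P_t\varphi]_{\rm Lip}\le\|\varphi\|_\infty/\sqrt{2t}$ and
\[
(P_t\varphi(x))^2\le P_t(\varphi^2)(x')\,e^{\|x-x'\|^2/(2t)}.
\]
\item[(e)] Suppose that $\gamma$ has full support, that log-concave measures $\gamma_n$ converge weakly to $\gamma$, and that $x_n\to x$ with $x_n$ in the support of $\gamma_n$. Then the transition probabilities from $x_n$ converge weakly to $\nu^x_t$.
\end{itemize}
\end{prop}

\noindent Statements (a) and (b) are the integrated variational inequality and the contraction property of \cite{asz}, and (e) is contained in \cite[Theorem 1.5]{asz}. By (a), $K$ is an $RCD(0,\infty)$ space, so that the Bakry--\'Emery gradient estimate holds \cite{ags}. Statements (c) and (d) are its standard consequences; see \cite{bgl}, \cite[section 6]{ags} and, for Wang's Harnack inequality in this setting, \cite{wa,li}.

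For the process $X$, the time $t$ is replaced by $\ep t$ in these statements. Taking $\sigma=\gamma_N$ in (a) and using Lemma \ref{stat}, we obtain for all $x\in K_N$ and $t>0$
\begin{equation}\label{apriori}
\begin{gathered}
\big(\E_x\|X_t-1\|^2\big)^{1/2}\le\|x-1\|+C\sqrt\ep,\\
\ep\,\cH\big(\Law(X_t)|\gamma_N\big)\le\frac{C}{t}\big(\|x-1\|^2+\ep\big).
\end{gathered}
\end{equation}

For $y\in\cY(J,M)$ we define $p(y)\in H$ by $U_{p(y)}=-\partial_\theta f'(y)$. Then $\la f'(y),z\ra=(p(y),z)$ for all measures $z$ of mass $0$, and \eqref{pde} reads $\partial_ty=-p(y)$.

\begin{lemma}\label{euler}
Let $x\in K_N$, $\tau>0$, $n\ge1$ and $y_0,\ldots,y_n\in\cY(J,M)$. Then
\begin{align*}
\big(\E_x\|X_{n\tau}-y_n\|^2\big)^{1/2}\le{}&\|x-y_0\|+C_{J,M}\,n\sqrt\ep+\tau\sqrt n\,\max_k\|p(y_k)\|\\
&+\sum_{k=0}^{n-1}\|y_{k+1}-y_k+\tau p(y_k)\| .
\end{align*}
\end{lemma}

\begin{proof}
Let $\mu_k:=\Law(X_{k\tau})$, and let $m(\cdot)$ denote the mean of a measure. Fix $k$ and set $p:=p(y_k)$, $\sigma:=\gamma_N^{y_k}$. The function $\log(d\sigma/d\gamma_N)$ is affine with gradient $Np$. Therefore
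\[
\cH(\mu_{k+1}|\gamma_N)-\cH(\sigma|\gamma_N)=\cH(\mu_{k+1}|\sigma)+N\big(p,m(\mu_{k+1})-m(\sigma)\big).
\]
Since $\cH(\mu_{k+1}|\sigma)\ge0$, Proposition \ref{known}(a) gives
\[
W_2^2(\mu_{k+1},\sigma)+2\tau\big(p,m(\mu_{k+1})-m(\sigma)\big)\le W_2^2(\mu_k,\sigma).
\]
Let $\sigma'$ be the translate of $\sigma$ by $-\tau p$. Expanding the square, we see that the left-hand side is exactly $W_2^2(\mu_{k+1},\sigma')-\tau^2\|p\|^2$. Hence
\[
W_2^2(\mu_{k+1},\sigma')\le W_2^2(\mu_k,\sigma)+\tau^2\|p\|^2 .
\]
By Lemma \ref{stat}, $\sigma$ and $\sigma'$ are within $C\sqrt\ep$ of $\delta_{y_k}$ and $\delta_{y_k-\tau p}$ respectively. So $d_k:=W_2(\mu_k,\delta_{y_k})$ satisfies
\[
d_{k+1}\le\big(d_k^2+\tau^2\|p\|^2\big)^{1/2}+2C\sqrt\ep+\|y_{k+1}-y_k+\tau p\| .
\]
The result follows by induction, using $((r+r')^2+r''^2)^{1/2}\le r+(r'^2+r''^2)^{1/2}$ for $r,r'\geq0$.
\end{proof}

We apply this to $y_k=S_{k\tau}y$, where $y$ is a smooth profile and $\tau=t/n$. Each term of the sum is $O(\tau^2)$. If $X_0=x_N\to x\in\cK$, we let $N\to\infty$ and then $n\to\infty$, and find $\limsup_N\E\|X_t-S_ty\|^2\le\|x-y\|^2$. Letting $y\to x$ we obtain
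\begin{equation}\label{hydro}
\lim_{N\to\infty}\E\|X_t-S_tx\|^2=0,\qquad t\ge0 .
\end{equation}

\section{Comparison with the linear equation}

We set $\alpha:=1/32$. The first result of this section is an estimate over one step, valid at all scales.

\begin{prop}\label{onestep}
Let $x\in K_N$ and $r:=\|x-1\|+\sqrt\ep$. For all $t\in[0,1]$,
\[
\E_x\big\|X_{1+t}-1-e^{-tB}(X_1-1)\big\|\le C\big(r^{1+\alpha}+r^{1-\alpha}\ep^{\alpha/2}\big).
\]
\end{prop}

\begin{proof}
We first prove that, for all $x\in K_N$, $\eta\in(0,1]$ and $n\geq1$,
\begin{equation}\label{stepA}
\begin{split}
\E_x\|X_t-1-e^{-tB}(x-1)\|\le{}&2\|(1-e^{-\eta B})(x-1)\|\\
&+C\Big(\frac b{\sqrt n}+b^2+n\sqrt\ep\Big),
\end{split}
\end{equation}
where $b:=\eta^{-2}\|x-1\|$. Let $y^s:=1+e^{-(s+\eta)B}(x-1)$. Expanding in the basis $(\be_k)$, we find
\[
\|y^s-1\|_\infty+\|\partial_\theta y^s\|_\infty+\|B^2(y^s-1)\|\le Cb,\qquad s\geq0 .
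\]
Fix $b_0>0$ such that $y^s\in\cY([\frac12,\frac32],1)$ whenever $b\le b_0$. If $b>b_0$, then $\|x-1\|\le b^2/b_0$ and \eqref{stepA} follows from \eqref{apriori}. If $b\le b_0$, then $\|p(y^s)\|\le Cb$ and
\[
\|p(y^s)-B(y^s-1)\|=\big\|(f''(y^s)-D)\,\partial_\theta y^s\big\|_2\le Cb^2 .
\]
With $\tau=t/n$ and $y_k=y^{k\tau}$, this gives $\|y_{k+1}-y_k+\tau p(y_k)\|\le C(\tau^2b+\tau b^2)$. Both $\|x-y^0\|$ and $\|y^t-1-e^{-tB}(x-1)\|$ are at most $\|(1-e^{-\eta B})(x-1)\|$. So \eqref{stepA} follows from Lemma \ref{euler}.

We turn to the proposition. If $r>1$ it follows from \eqref{apriori}, so let $r\le1$. We apply \eqref{stepA} with initial point $X_1$. By \eqref{apriori}, $\E_x\|X_1-1\|^2\le Cr^2$, and Lemma \ref{smooth} applies to the law of $X_1$ with $w\le Cr$. Hence the quantity to be estimated is at most
\[
Cr\Big(\eta^{1/4}+\eta^{-2}n^{-1/2}+\eta^{-4}r+n\frac{\sqrt\ep}r\Big).
\]
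Let $q:=\max(r,\sqrt\ep/r)\le1$, and choose $\eta=q^{1/8}$, $n=\lceil q^{-2/3}\rceil$. The four terms in brackets are at most $q^{1/32}$, $q^{1/12}$, $q^{1/2}$ and $2q^{1/3}$.
\end{proof}

We now iterate this estimate up to the time $t_N$. Notice that $e^{-\lambda t_N}=\sqrt\ep$.

\begin{prop}\label{long}
There is $\varrho>0$ with the following property. If $x\in K_N$ and $\|x-1\|\le\varrho$, then $\E_x\|X_t-1\|\le Ce^{-\lambda t}$ for $t\le t_N$. Moreover, for all integers $T\ge1$ and all $t\in[T,t_N]$,
\begin{equation}\label{key}
e^{\lambda t}\,\E_x\big\|X_t-1-e^{-(t-T)B}(X_T-1)\big\|\le C\big(e^{-\alpha\lambda T}+e^{-\alpha\lambda(t_N-t)}\big).
\end{equation}
\end{prop}

\begin{proof}
We set
\[
r_n:=\E_x\|X_n-1\|+\sqrt\ep,\qquad R_{n,s}:=X_{n+s}-1-e^{-sB}(X_n-1).
\]
Let $1\le n\le t_N$ and $s\in[0,1]$. The variable $\rho:=\|X_{n-1}-1\|+\sqrt\ep$ has mean $r_{n-1}$. By Proposition \ref{known}(c) its variance is at most $2\ep n$. Hence
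\[
\E_x\rho^{1+\alpha}\le r_{n-1}^{1+\alpha}+(2\ep n)^{(1+\alpha)/2}\le r_{n-1}^{1+\alpha}+\sqrt\ep,\qquad \E_x\rho^{1-\alpha}\le r_{n-1}^{1-\alpha}.
\]
We apply Proposition \ref{onestep} conditionally on $X_{n-1}$. Since $\sqrt\ep\le r_{n-1}^{1-\alpha}\ep^{\alpha/2}$, we obtain
\begin{equation}\label{Rn}
\E_x\|R_{n,s}\|\le C\big(r_{n-1}^{1+\alpha}+r_{n-1}^{1-\alpha}\ep^{\alpha/2}\big).
\end{equation}
As $e^{-B}$ has norm $e^{-\lambda}$, it follows that
\begin{equation}\label{rec}
r_{n+1}\le e^{-\lambda}r_n+C\big(r_{n-1}^{1+\alpha}+r_{n-1}^{1-\alpha}\ep^{\alpha/2}\big),\qquad 1\le n\le t_N .
\end{equation}

We first derive a decay rate close to $\lambda$. Choose $\lambda'<\lambda$ with $\lambda'(1+\alpha)>\lambda$, and $\delta>0$ with $e^{-\lambda}+\delta e^{\lambda'}\le e^{-\lambda'}$. By \eqref{apriori}, $r_n\le2\varrho$ for all $n$. If $\varrho$ is small enough, \eqref{rec} and Young's inequality give
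\[
r_{n+1}\le e^{-\lambda}r_n+\delta r_{n-1}+C\sqrt\ep .
\]
By induction, $r_n\le C(e^{-\lambda'n}+\sqrt\ep)\le Ce^{-\lambda'n}$ for $n\le t_N$.

Let now $M_*:=\max_{n\le t_N}e^{\lambda n}r_n$. Using the last bound in \eqref{rec}, we find
\[
e^{\lambda(n+1)}r_{n+1}\le e^{\lambda n}r_n+Ce^{-(\lambda'(1+\alpha)-\lambda)n}+CM_*^{1-\alpha}e^{-\alpha\lambda(t_N-n)}.
\]
Summing over $n$ gives $M_*\le C+CM_*^{1-\alpha}$, so $M_*\le C$. This proves the first assertion at integer times, and \eqref{apriori} extends it to all $t\le t_N$.

Going back to \eqref{Rn}, we now have
\[
\E_x\|R_{n,s}\|\le Ce^{-\lambda n}\big(e^{-\alpha\lambda n}+e^{-\alpha\lambda(t_N-n)}\big).
\]
With $k:=\lfloor t\rfloor$, the difference in \eqref{key} equals
\[
\sum_{n=T}^{k-1}e^{-(t-n-1)B}R_{n,1}+R_{k,t-k}.
\]
We obtain \eqref{key} by summing two geometric series.
\end{proof}

\section{The cutoff profile}

\subsection{The amplitude}

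\begin{proof}[Proof of Theorem \ref{gen}{\rm(b)}]
The first assertion is \eqref{hydro}. Let $x\in\cK$ with $\|x-1\|<\varrho$, and choose $x_N\in K_N$ with $x_N\to x$. Letting $N\to\infty$ in \eqref{key} gives
\[
\big\|e^{\lambda t}(S_tx-1)-e^{\lambda t}e^{-(t-T)B}(S_Tx-1)\big\|\le Ce^{-\alpha\lambda T},\qquad t\ge T .
\]
Let $\Pi$ be the orthogonal projection on $\R\be_1$. As $t\to\infty$,
\begin{equation}\label{proj}
e^{\lambda t}e^{-(t-T)B}\to e^{\lambda T}\Pi\qquad\text{in operator norm.}
\end{equation}
Since $T$ is arbitrary, $e^{\lambda t}(S_tx-1)$ converges to a multiple of $\be_1$, uniformly in such $x$. Thus $a$ is defined and continuous near $1$. For any $x\in\cK$ we have $\|S_Tx-1\|<\varrho$ for large $T$. Hence \eqref{amp} holds with
\begin{equation}\label{shift}
a(x)=e^{\lambda T}a(S_Tx),
\end{equation}
and $a$ is continuous on $\cK$.

Let finally $y_0=1+r\cos(\pi\,\cdot)$ with $r>0$ small, and set $a_t:=\la\cos(\pi\,\cdot),y_t\ra$. By \eqref{pde},
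\[
\dot a_t=-\pi^2\la\cos(\pi\,\cdot),f'(y_t)\ra=-\lambda a_t+O\big(\|y_t-1\|_2^2\big).
\]
By \eqref{L2}, $\|y_t-1\|_2^2\le r^2e^{-3\lambda t/2}$. Therefore $a(y_0)=\lim e^{\lambda t}a_t=r/2+O(r^2)>0$.
\end{proof}

\subsection{Convergence in the window}

We set $\xi_t:=\sqrt N(X_t-1)$. This is the diffusion of $\tilde\gamma_N$, and we denote its semigroup by $P^N$. The diffusion of $\cG$ is the Ornstein--Uhlenbeck process, with semigroup $P^\infty$ and transition probabilities
\[
\cN\big(e^{-tB}z,\,(1-e^{-2tB})B^{-1}\big).
\]
By Lemma \ref{stat}, Proposition \ref{known}(e) applies. By Skorohod's representation theorem it extends to weakly convergent initial laws.

\begin{proof}[Proof of Theorem \ref{gen}{\rm(c)}]
Set $z_x:=2a(x)\cos(\pi\,\cdot)$ and $\cG_s:=\cN(e^{-\lambda s}z_x,B^{-1})$. We first prove that
\begin{equation}\label{weak}
\Law(\xi_{t_N+s})\to\cG_s\qquad\text{weakly in }H,\quad s\in\R .
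\end{equation}
By \eqref{hydro}, \eqref{shift} and the Markov property at a large fixed time, it is enough to consider the case $\|x-1\|<\varrho$.

Fix $L>\max(0,-s)$. We use \eqref{key} with $t=t_N-L$, so that $\sqrt N=e^{\lambda L}e^{\lambda t}$. By \eqref{hydro} and \eqref{proj},
\begin{align*}
&\limsup_{N\to\infty}\E\|\xi_{t_N-L}-e^{\lambda L}z_x\|\\
&\qquad\le e^{\lambda L}\Big(Ce^{-\alpha\lambda T}+Ce^{-\alpha\lambda L}+\|e^{\lambda T}\Pi(S_Tx-1)-z_x\|\Big).
\end{align*}
Letting $T\to\infty$, the right-hand side becomes $Ce^{(1-\alpha)\lambda L}$.

The laws of $\xi_{t_N-L}$ are tight. Indeed $\E\|\xi_{t_N-L-1}\|$ is bounded, by Proposition \ref{long}. Given $\xi_{t_N-L-1}=z$, the law of $\xi_{t_N-L}$ has entropy at most $C(1+\|z\|^2)$ with respect to $\tilde\gamma_N$, by \eqref{apriori}. And measures of bounded entropy with respect to a tight family form a tight family.

Along a subsequence, therefore, $\xi_{t_N-L}$ converges in law to some $\zeta$ with $\E\|\zeta-e^{\lambda L}z_x\|\le Ce^{(1-\alpha)\lambda L}$. Along the same subsequence, $\xi_{t_N+s}$ converges in law to the Ornstein--Uhlenbeck process started at $\zeta$ and run for a time $L+s$. The law of the latter is at $W_1$-distance at most
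\[
Ce^{-\lambda(L+s)}\big(e^{(1-\alpha)\lambda L}+1\big)
\]
from $\cG_s$. This tends to $0$ as $L\to\infty$, and \eqref{weak} follows.

We pass to total variation. Since $\|B^{1/2}z_x\|=\sqrt{2D}\,|a(x)|$, we have
\[
\TV(\cG_s,\cG)=\erf\Big(\tfrac12\sqrt D\,|a(x)|\,e^{-\lambda s}\Big).
\]
The lower bound in (c) follows from \eqref{weak} and the weak lower semicontinuity of $\TV$. For the upper bound, let $\delta>0$ and let $\varphi$ be Borel with values in $[0,1]$. Then
\[
\E\varphi(\xi_{t_N+s})-\tilde\gamma_N(\varphi)=\E P^N_\delta\varphi(\xi_{t_N+s-\delta})-\tilde\gamma_N(P^N_\delta\varphi).
\]
By Proposition \ref{known}(d), $P_\delta^N\varphi$ extends to a $(2\delta)^{-1/2}$-Lipschitz function from $H$ to $[0,1]$. Weak convergence is uniform over such functions. Hence the upper limit of the distance in (c) is at most $\TV(\cG_{s-\delta},\cG)$, and we let $\delta\to0$.
\end{proof}

\subsection{The worst initial condition}

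\begin{proof}[Proof of Theorem \ref{gen}{\rm(d)}]
The set $\cK$ is compact, and each of its points is a limit of points of $K_N$. So by (c) the supremum converges to $\erf(\frac12\sqrt D\max|a|\,e^{-\lambda s})$. It remains to locate the maximum.

If $y,\bar y$ are smooth solutions of \eqref{pde}, then $U:=U_{\bar y-y}$ vanishes at $0$ and $1$ and solves $\partial_tU=\partial_\theta(k\,\partial_\theta U)$ for a smooth positive function $k$. Hence the inequality $U\ge0$ is preserved in time. Since $\la\cos(\pi\,\cdot),\bar y-y\ra=\pi\int_0^1U\sin(\pi\theta)\,d\theta$, this inequality implies $a(\bar y_0)\ge a(y_0)$.

Given a smooth profile $y_0$, we take $\bar y_0$ proportional to $y_0\exp(n\cos(\pi\,\cdot))$. The ratio $\bar y_0/y_0$ is decreasing, so $U\ge0$ initially. Moreover $\bar y_0\to\delta_0$ as $n\to\infty$. By continuity and density, $a\le a(\delta_0)$ on $\cK$. The reflection $\theta\mapsto1-\theta$ changes the sign of $a$, so $|a|\le a(\delta_0)$.
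\end{proof}

\section{The spectral gap}

We prove Theorem \ref{gen}(a). The difficulty is to show that the low eigenfunctions of $P^N$ do not escape to infinity; compare with the spectral convergence results of \cite{gms}. We write $|\cdot|_N$ for the norm of $L^2(\tilde\gamma_N)$. By Lemma \ref{stat} we can choose points $z_N$ in the support of $\tilde\gamma_N$ with $\|z_N\|\le C$. Let $\chi_R$ be the indicator function of $\{z:\|z-z_N\|\ge R\}$.

\begin{lemma}\label{tail}
There are $t_0,C<\infty$ such that, for all $R\ge1$, all $N\geq N(R)$ and all $\varphi\in L^2(\tilde\gamma_N)$,
\[
|\chi_RP^N_{t_0}\varphi|_N\le Ce^{-R/4}|\varphi|_N .
\]
\end{lemma}

\begin{proof}
Let $z$ be in the support of $\tilde\gamma_N$, with $\chi_R(z)=1$. Let $z'$ be the point of the segment $[z_N,z]$ at distance $R$ from $z_N$. It belongs to the support, which is convex. By \eqref{apriori} and the second bound in Lemma \ref{smooth}, for $t_0\geq1$,
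\[
\E_{z'}\|\xi_{2t_0}\|\le C\big(1+Rt_0^{-1/2}+R^2N^{-1/2}\big),
\]
with $C$ independent of $t_0$ and $R$. We fix $t_0$ with $Ct_0^{-1/2}\le1/2$. By Proposition \ref{known}(b), for $N\ge N(R)$,
\[
\E_z\|\xi_{2t_0}\|\le\|z-z'\|+R/2+C\le\|z\|-R/2+C .
\]
Let $\Psi(z):=e^{\|z\|}$. By Proposition \ref{known}(c), $P^N_{2t_0}\Psi\le Ce^{-R/2}\Psi$ on $\{\chi_R=1\}$.

Let now $\psi=\chi_R\psi\in L^2(\tilde\gamma_N)$. We have
\[
2\psi(z)\psi(\bar z)\le\psi(z)^2\frac{\Psi(\bar z)}{\Psi(z)}+\psi(\bar z)^2\frac{\Psi(z)}{\Psi(\bar z)} .
\]
By reversibility, this gives
\[
|P^N_{t_0}\psi|_N^2=\int\psi\,P^N_{2t_0}\psi\,d\tilde\gamma_N\le\int\psi^2\,\frac{P^N_{2t_0}\Psi}\Psi\,d\tilde\gamma_N\le Ce^{-R/2}|\psi|_N^2 .
\]
This bounds the operator $P^N_{t_0}\chi_R$, and hence its adjoint.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gen}{\rm(a)}]
The function $(\be_1,\cdot)$ has energy at most $1$, and its variance tends to $1/\lambda$ by Lemma \ref{stat}. So $\limsup\gap_N\le\lambda$.

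Suppose that $\gap_N\to\ell\le\lambda$ along a subsequence. Choose $\varphi_N$ with mean $0$ and $|\varphi_N|_N=1$, whose spectral measure is carried by $[\gap_N,\gap_N+\ep]$. Then $|P^N_t\varphi_N-e^{-\ell t}\varphi_N|_N\to0$ for each $t$. By Lemma \ref{tail},
\[
\limsup_N|\chi_R\varphi_N|_N\le Ce^{-R/4}.
\]

Moreover $\varphi_N=P^N_1\psi_N$ with $|\psi_N|_N\le C$. For large $R$ the ball $\{\chi_R=0\}$ has measure at least $1/2$. The Harnack inequality of Proposition \ref{known}(d) extends to $L^2$ by truncation. Integrating it over $x'$ in this ball, we find $|\varphi_N|\le Ce^{R^2}$ on the ball.

Hence, for fixed $R$, the functions $P_1^N((1-\chi_R)\varphi_N)$ are uniformly bounded and uniformly Lipschitz, again by Proposition \ref{known}(d). We extend them to $H$ with the same bounds. A subsequence converges, uniformly on compact sets, to a bounded Lipschitz function $\varphi$. Since $(\tilde\gamma_N)$ is tight,
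\[
\limsup_N|\varphi-e^{-\ell}\varphi_N|_N\le Ce^{-R/4}.
\]
By Lemma \ref{stat} and Proposition \ref{known}(e) we obtain, up to errors $O(e^{-R/4})$,
\[
\int\varphi\,d\cG=0,\qquad\int\varphi^2\,d\cG=e^{-2\ell},\qquad\int\varphi\,P_1^\infty\varphi\,d\cG=e^{-3\ell}.
\]
The Ornstein--Uhlenbeck process has spectral gap $\lambda$, so that
\[
\int\varphi\,P_1^\infty\varphi\,d\cG\le e^{-\lambda}\int\varphi^2\,d\cG+\Big(\int\varphi\,d\cG\Big)^2 .
\]
Letting $R\to\infty$ gives $e^{-3\ell}\le e^{-\lambda-2\ell}$, that is, $\ell\ge\lambda$.
\end{proof}

\section{The Ginzburg--Landau model}\label{secgl}

We now prove the counterpart of Theorem \ref{main} on the lattice. Let $I$ be $(0,\infty)$ or $\R$, and let $V:I\to\R$ be convex with $\int_Ie^{-V}=1$. We assume no smoothness, strict convexity or growth condition.

Let $\pi_N$ be the law of $N\geq2$ independent spins $\phi_1,\ldots,\phi_N$ with density $e^{-V}$, conditioned on $\sum_i\phi_i=N$. Other values of the mean spin reduce to this one by an affine change of variables. The conservative Ginzburg--Landau diffusion $\phi(t)$ is the process associated with the Dirichlet form
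\begin{equation}\label{glform}
\sum_{i=1}^{N-1}\int\big(\partial_iF-\partial_{i+1}F\big)^2\,d\pi_N .
\end{equation}
In terms of the partial sums of the spins, it is the Langevin dynamics of the interfaces considered in \cite{cll}.

The function $\Lambda(h):=\log\int_Ie^{hv-V(v)}dv$ is finite on an open interval, and $\Lambda'$ is a diffeomorphism from this interval onto $I$. Let $f$ be the Legendre transform of $\Lambda$. Then $1/D$ is the variance of the exponential tilt of $e^{-V}$ which has mean $1$.

\begin{theorem}\label{gl}
The spectral gap of \eqref{glform} is $(\pi^2D+o(1))N^{-2}$. If the measures $N^{-1}\sum_i\phi_i(0)\,\delta_{i/N}$ converge in $1+H$ to $x$, then for all $s\in\R$ the total variation distance to $\pi_N$ at time
\[
N^2\Big(\frac{\log N}{2\pi^2D}+s\Big)
\]
converges to $\erf(\frac12\sqrt D\,|a(x)|\,e^{-\pi^2Ds})$. If $I=(0,\infty)$, the worst-case distance converges to the same expression with $x=\delta_0$, and $a(\delta_0)>0$.
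\end{theorem}

\begin{proof}
Let $\mu_N$ be the law of $N^{-1}\sum_i\phi_i\delta_{i/N}$ for independent spins, and let $\gamma_N$ be its law under $\pi_N$. Both are log-concave, and the support of $\gamma_N$ is contained in $\cK$.

We have $\log Z_N(h)=\sum_i\Lambda(h(i/N))$. The error in \eqref{GC} is therefore at most the total variation of $\Lambda(h+g)-\Lambda(h)$, which is $O(\|g\|_{BV})$. The function \eqref{cont} is, up to scaling, a convolution of at least two bounded integrable functions, so it is continuous. By Lemma \ref{cond}, $(\gamma_N)$ has free energy $f$.

The vectors $\sqrt N(\delta_{i/N}-\delta_{(i+1)/N})$, $i<N$, are orthonormal in $H$ and span the directions of $K_N$. The derivative along the $i$-th one is $N^{3/2}(\partial_i-\partial_{i+1})$. So the Dirichlet form of $X$ is $N^2$ times \eqref{glform}, and we apply Theorem \ref{gen}.
\end{proof}

\section{Proof of Lemma \ref{adia}}\label{adiaproof}

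By scaling, the spectral gap of $\mathsf L_v$ is at least some $\kappa>0$ for $v\in J'$. Also $\psi_v(r)=v^{1/6}\psi_1(v^{1/3}r)$, so $v\mapsto\psi_v$ is Lipschitz from $J'$ to $L^2$. All norms in this section are $L^2$ norms or operator norms.

Suppose first that $v$ is a step function, with values $v_1,\ldots,v_n$ on consecutive intervals of lengths $l_1,\ldots,l_n$. By the Feynman--Kac formula,
\[
\mathsf T=\mathsf T_1\cdots\mathsf T_n,\qquad \mathsf T_i:=\exp\big(-l_i(\mathsf L_{v_i}-\mathsf E(v_i))\big).
\]
We write $\psi^i:=\psi_{v_i}$ and $\Delta_i:=|v_{i+1}-v_i|$, and we let $Q_i$ be the orthogonal projection on the complement of $\psi^i$. Each $\mathsf T_i$ is a symmetric contraction which fixes $\psi^i$, and
\[
\|\mathsf T_iQ_i\|\le e^{-\kappa l_i},\qquad \|Q_i-Q_{i+1}\|\le C\Delta_i .
\]
Thus $q_i:=\|Q_i\mathsf T_i\cdots\mathsf T_n\|$ satisfies
\begin{equation}\label{qrec}
q_i\le e^{-\kappa l_i}\big(q_{i+1}+C\Delta_i\big),\qquad q_n\le e^{-\kappa l_n}.
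\end{equation}
Grouping the jumps of $v$ in intervals of length one, we find
\[
\sum_{j\ge i}e^{-\kappa(l_i+\dots+l_j)}\Delta_j\le C\delta .
\]
Hence $\|Q_1\mathsf T\|\le C\delta+e^{-\kappa L}$. The same argument, applied to the adjoint, gives the same bound for $\|\mathsf TQ_n\|$.

It remains to estimate $\la\psi^1,\mathsf T\psi^n\ra_{L^2}$. We write
\[
\mathsf T_i\cdots\mathsf T_n\psi^n=b_i\psi^i+w_i,\qquad w_i\perp\psi^i,
\]
so that $|b_i|\le1$, $b_n=1$ and $w_n=0$. The norms $\|w_i\|$ satisfy the recursion in \eqref{qrec}, whence $\|w_i\|\le C\delta$. Moreover
\[
b_i=b_{i+1}\la\psi^i,\psi^{i+1}\ra_{L^2}+\la\psi^i-\psi^{i+1},w_{i+1}\ra_{L^2},
\]
and $1-\la\psi^i,\psi^{i+1}\ra_{L^2}=\frac12\|\psi^i-\psi^{i+1}\|^2$. Therefore
\[
|b_i-b_{i+1}|\le C\Delta_i^2+C\delta\Delta_i\le C\delta\Delta_i ,
\]
and $|b_1-1|\le C\delta V_0$. This proves the lemma for step functions.

For general $v$, we sample $v$ at the left endpoints of a regular partition of mesh at most one. The resulting step functions satisfy the hypotheses with $2\delta$ in place of $\delta$, and their last value is within $\delta$ of $v(L)$. As the mesh tends to $0$, they converge to $v$ boundedly and almost everywhere. By dominated convergence the corresponding operators converge weakly to $\mathsf T$, and the estimate passes to the limit. \qed

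\end{document}
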